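# The trivialization threshold of spherical spin glasses is sharp, and the transition is of third order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belius, Černý, Nakajima and Schmidt proved that a mixed spherical spin glass in an external field $h>h_c$ has only two critical points, and conjectured that $h_c$ is sharp. We prove this for every mixture: for $h<h_c$ there are exponentially many uniformly nondegenerate local maxima, with probability exponentially close to one. We also show that the typical exponential growth rate of the number of critical points has order $(h_c-h)^3$ as $h\uparrow h_c$, whereas the rate of the mean has order $(h_c-h)^2$.

## 1. Introduction

Let $\xi(s)=\sum_{p\ge1}\xi_ps^p$ have nonnegative coefficients, radius of convergence greater than one, and $\xi''(1)>0$. Let $\mathbf u\in\mathbb R^N$ be a unit vector, $h\ge 0$, and $G_p$ independent tensors with i.i.d. standard Gaussian entries. Put
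$$H(\sigma)=h\,\mathbf u\cdot\sigma+N^{-1/2}\sum_{p\ge1}\sqrt{\xi_p}\,\langle G_p,\sigma^{\otimes p}\rangle .$$
This is $N^{-1}H_N^h$ in the notation of [BCNS]. Rescaling $H$ does not move its critical points, so **we normalise $\xi''(1)=1$**. Set
$$\varepsilon=1-\xi'(1)-h^2 .$$
When $\xi'(1)\le 1$, this is $h_c^2-h^2$ with $h_c=\sqrt{\xi''(1)-\xi'(1)}$.

A critical point on the unit sphere satisfies $\nabla H(\sigma)=\mu\sigma$, and we call $\mu$ its *multiplier*. Its spherical Hessian is $(\nabla^2H(\sigma)-\mu)|_{\sigma^\perp}$. Let $\mathcal N$ count critical points and $\mathcal N^{\max}$ count local maxima. We write *w.e.h.p.* for "with probability at least $1-e^{-c_0N}$ for some $c_0>0$ and all large $N$".

### Previous results

- If $\varepsilon<0$, then $\mathbb P(\mathcal N=2)\to1$ [BCNS, Theorem 1.1], extending [Fy]. For $\varepsilon>0$, the same paper computes $\lim N^{-1}\log\mathbb E\mathcal N$, which is asymptotic to $\varepsilon^2/(4h_c^4)$ as $h\uparrow h_c$. It conjectures that $h_c$ is sharp.
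- Huang and Sellke strengthened triviality to cover approximate critical points and several species [HS1]. Below the threshold they constructed exponentially many *approximate* critical points [HS2]. They ask whether the quenched trivial regime can be strictly larger than the annealed one, and describe their result as a partial answer [HS1, Question (2)].
- Without a field, counts of critical points concentrate for pure models at extreme energies [Su1], and at all energies when $p\ge32$ [SZ]. Near-pure models are treated in [BSZ]. For all mixtures without a field, Belius and Schmidt [BS] matched two moments of the number of local maxima on the exponential scale, and conjectured concentration. See [Su3] for a survey.
- For pure models with a field, sharpness and a gap between typical and mean counts were predicted by the replica method [RBBC].

I know of no earlier theorem giving exponentially many exact critical points up to $h_c$.

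### New results

**Theorem 1 (sharpness).** For every $\xi$ and $h$ with $\varepsilon>0$ there is $c_0>0$ such that, w.e.h.p., $H$ has at least $e^{c_0N}$ local maxima with spherical Hessian $\preceq-c_0I$.

This proves the conjecture of [BCNS] and answers the question of [HS1] for one species.

**Theorem 2 (third-order transition).** Fix $\xi$ with $\xi'(1)<1$. There are $C,\varepsilon_0>0$ such that for each $h$ with $0<\varepsilon<\varepsilon_0$, w.e.h.p.
$$\frac{\varepsilon^3}{200}\le\frac1N\log\mathcal N^{\max}\le\frac1N\log\mathcal N\le C\varepsilon^3 .$$
In particular, just below $h_c$, $\mathcal N$ is exponentially smaller than $\mathbb E\mathcal N$.

The proof also gives Conjecture 1.2 of [BS]. Define
$$\mathcal D(\mu)=\int_{-2}^2\log|\mu-s|\,\frac{\sqrt{4-s^2}}{2\pi}\,ds,\qquad \Sigma_\beta(\mu)=\frac12-\frac12\log\beta-\frac{\mu^2}{2(1+\beta)}+\mathcal D(\mu).$$

**Theorem 3.** Let $h=\xi_1=0$ and $B=\xi'(1)<1$. Let $\mu\ge2$ satisfy $\Sigma_B(\mu)\ge0$, and let $\iota>0$. Then $N^{-1}\log$ of the number of local maxima with multiplier in $[\mu-\iota,\mu+\iota]$ converges in probability to $\Sigma_B(\max\{2,\mu-\iota\})$.

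We do not treat $h=h_c$, and we do not determine the exact growth rate in the presence of a field.

### Method and credit

For the lower bound we construct a centre inside the ball and apply the second moment method on the band around it. Bands come from Subag [Su2], and iterative conditioning from Bolthausen [Bo]. The centre is a version of the output of Sellke's two-phase algorithm [Se]. Following a second moment bound by concentration goes back to Frieze [Fr].

A maximum on the band may have an unstable direction transverse to it, as observed in [RBC]. We exclude this by an explicit Schur complement computation and a Hardy-type inequality.

For the upper bound we cover the sphere adaptively, as Belius [Be] does for the free energy. We then apply a conditional Kac–Rice bound at a suitably chosen stage of the covering.

## 2. Notation and standard facts

Assume $\varepsilon>0$ throughout. This forces $\xi_p>0$ for some $p\ge3$. Put $\tilde\xi(s)=\xi(s)+h^2s$ and $\zeta=\tilde\xi'$, so that $\zeta(1)=1-\varepsilon$ and $\zeta'(1)=1$. For $q\in[0,1)$ write
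$$\delta=1-q,\quad c=\zeta'(q),\quad T=\zeta''(q),\quad B=\frac{\zeta(1)-\zeta(q)}{\delta},\quad b=1-B .$$
These do not depend on $h$. By convexity, $B$ increases with $q$, $c<B<1$, and $B-c\le b$. Also $b/\delta$ is bounded above and away from zero, and as $\delta\to0$,
$$b=\tfrac12T\delta+O(\delta^2),\qquad c=1-2b+O(\delta^2).\tag{1}$$

Recall that $\mathcal D(\mu)=\mu^2/4-1/2$ for $|\mu|\le2$, and that $\mathcal D(\pm(g+g^{-1}))=g^2/2-\log g$ for $0<g\le1$. Consequently
$$\Sigma_\beta(\mu)\le\Sigma^0_\beta(\mu):=\frac12\log\frac1\beta-\frac{\mu^2}4\,\frac{1-\beta}{1+\beta},\tag{2}$$
with equality for $|\mu|\le2$. With $w=\frac12\log\frac1\beta$ we have $\Sigma_\beta(2)=w-\tanh w$. This decreases in $\beta$, is positive for $\beta<1$, and is asymptotic to $(1-\beta)^3/24$ as $\beta\to1$. Moreover
$$\Sigma_\beta(\mu)\le0\quad\text{for all }\beta\ge1,\ \mu\in\mathbb R.\tag{3}$$
Indeed, the maximum over $\beta\ge1$ is at $\beta=1$ if $|\mu|\le2$, and at $\beta=g^{-2}$ if $|\mu|=g+g^{-1}$. In both cases it is zero.

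We write $o_\iota(1)$ for an error that vanishes when $N\to\infty$ and then $\iota\to0$. We use three standard facts.

**Regularity.** Fix $r_0>1$ with $r_0^2$ less than the radius of convergence. Let $\|f\|$ be the supremum, over the ball of radius $r_0$, of the operator norms of the derivatives of $f$ of order at most three. There is $L$ such that $\|H\|\le L$ w.e.h.p. Moreover, changing $G=(G_p)$ by $s\sqrt N$ in $\ell^2$ changes $H$ by at most $Ls$ in this norm. Both statements follow because the injective norm of $G_p$ is $1$-Lipschitz with mean $O(p\sqrt N)$.

**Kac–Rice** [AW, Chapter 6]. Let $F$ be a smooth Gaussian field with nondegenerate gradient. For a nonnegative lower semicontinuous weight $w=w(\sigma,\mu,F)$,
$$\mathbb E\sum_{\nabla F(\sigma)=\mu\sigma}w=\iint p_{\nabla F(\sigma)}(\mu\sigma)\,\mathbb E\Big[w\,\big|\det(\mu-\nabla^2F(\sigma))|_{\sigma^\perp}\big|\ \Big|\ \nabla F(\sigma)=\mu\sigma\Big]\,d\sigma\,d\mu .$$
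The analogous formula holds for pairs of points whose gradients are jointly nondegenerate.

**Splitting by degree.** Suppose the covariance of a centred Gaussian field depends on the components $\tau,\tau'$ of its arguments in some subspace only through a power series in $\tau\cdot\tau'$. Then the parts of the field of degree $0,1,2,\dots$ in $\tau$ are independent. Their covariances are the terms of the series.

## 3. Adapted frames

Assume $\zeta(0)>0$. Fix $d$, independent of $N$, and $x\in\mathbb R^d$ with $|x|\le r_0$ and $x_1,\dots,x_{d-1}\ne0$. Put
$$m_k=(x_1,\dots,x_k,0,\dots,0),\qquad q_k=|m_k|^2,\qquad c_k=\zeta'(q_k).$$
For $0\le k<d$, let $e_{k+1}$ be the normalised component of $\nabla H(\sum_{j\le k}x_je_j)$ orthogonal to $e_1,\dots,e_k$. Identify $V=\operatorname{span}(e_1,\dots,e_d)$ with $\mathbb R^d$, and write $\sigma=y+\tau$ with $y\in V$, $\tau\perp V$.

Define $z\in\mathbb R^d$ and an $\mathbb R^d$-valued function $\varphi$ by $\varphi_1=z_1=\sqrt{\zeta(0)}$ and
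$$z_{k+1}=\sqrt{\zeta(q_k)-\zeta(q_{k-1})},\qquad \varphi_{k+1}(y)=\frac{\zeta(y\cdot m_k)-\zeta(y\cdot m_{k-1})}{z_{k+1}} .$$
Put $\bar H(y)=y\cdot\varphi(y)$ and $J=D\varphi(x)$. By telescoping,
$$\varphi(x)=z,\qquad z\cdot\varphi(y)=\zeta(y\cdot m_{d-1}).\tag{4}$$

**Lemma 1.**

(a) For every $\iota>0$, w.e.h.p. $\|H|_V-\bar H\|\le\iota$.

(b) Given $e_1,\dots,e_d$ and $H|_V$, the field $\tilde H(\sigma)=H(\sigma)-H(y)$ is centred Gaussian, with
$$N\operatorname{Cov}(\tilde H(\sigma),\tilde H(\sigma'))=\tilde\xi(\sigma\cdot\sigma')-\tilde\xi(y\cdot y')-(\varphi(y)\cdot\varphi(y'))\,\tau\cdot\tau'.\tag{5}$$

(c) The vector $\nabla\tilde H(\sigma)$ is nondegenerate for $\sigma\notin V$. The derivatives of $\varphi$ of order at most two are bounded on the unit ball, uniformly in $x$.

*Proof.* We prove (a) and (b) by induction. Suppose they hold for $d$. The part of $\tilde H$ of degree one in $\tau$ is $\tau\cdot F(y)$. The coordinates of $F$ are i.i.d., with covariance $N^{-1}K$, where
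$$K(y,y')=\zeta(y\cdot y')-\varphi(y)\cdot\varphi(y').$$
By (4), $K(y,m_d)=z_{d+1}\varphi_{d+1}(y)$ and $K(m_d,m_d)=z_{d+1}^2$. We have $F(m_d)=|F(m_d)|e_{d+1}$, and $|F(m_d)|$ concentrates exponentially at $z_{d+1}$. Regression on $F(m_d)$ gives
$$\tilde H(\sigma)=\frac{|F(m_d)|}{z_{d+1}}(\sigma\cdot e_{d+1})\varphi_{d+1}(y)+H'(\sigma).$$
Here $H'$ is independent of $F(m_d)$, and its covariance is (5) with $\varphi_{d+1}$ appended to $\varphi$.

Split $H'$ by degree in the component orthogonal to $V\oplus\mathbb Re_{d+1}$. The part of degree zero is $N^{-1/2}$ times a fixed smooth Gaussian field in $d+1$ variables, which gives (a). The remainder is independent of it and gives (b). The case $d=1$ is the same, because $\nabla H(0)$ is independent of $H(\sigma)-\sigma\cdot\nabla H(0)$ and its norm concentrates at $z_1$.

For (c), take $p\ge3$ with $\xi_p>0$. The terms of $\tilde H$ of degree at least two in $\tau$ have their unconditioned law. So $\tilde H$ has an independent summand with full support among homogeneous polynomials of degree $p$ that vanish to second order on $V$. These include $\sigma'\mapsto(\tau\cdot\sigma')^{p-1}(v\cdot\sigma')$, whose gradients at $\sigma$ fill $\mathbb R^N$ as $v$ varies. Finally, $K$ is positive semidefinite. Applying the same derivative in $y$ and $y'$ and setting $y=y'$ bounds that derivative of $\varphi$. ∎

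## 4. A two-point inequality

Fix $q\in[0,1)$ and $n=N-O(1)$. Let $\mathcal H$ be the centred Gaussian field in $n$ variables with covariance $N^{-1}\Xi(\omega\cdot\omega')$, where
$$\Xi(\alpha)=\delta^{-2}\big[\tilde\xi(q+\delta\alpha)-\tilde\xi(q)-\zeta(q)\delta\alpha\big].$$
For $|\omega|=1$, the gradient $\nabla\mathcal H(\omega)$ has covariance $N^{-1}(BI+\omega\omega^{\mathsf T})$. Hence
$$|S^{n-1}|\,p_{\nabla\mathcal H(\omega)}(\mu\omega)\,e^{N\mathcal D(\mu)}=e^{N\Sigma_B(\mu)+o(N)}.\tag{6}$$
For unit vectors with $\omega\cdot\omega'=\alpha$, put
$$\mathcal I=|S^{n-1}||S^{n-2}|(1-\alpha^2)^{(n-3)/2}\,p_{\nabla\mathcal H(\omega),\nabla\mathcal H(\omega')}(\mu_1\omega,\mu_2\omega').$$
The next lemma is a quantitative form of [BS, Theorem 3.1]. Its last step follows [BS], and the Schwarz–Pick lemma replaces their main algebraic argument.

**Lemma 2.** Let $\Sigma_B(\mu)\ge0$ and $s_1>0$. Uniformly for $-\iota\le\alpha\le1-s_1$ and $|\mu_i-\mu|\le\iota$,
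$$\frac1N\log\mathcal I+2\mathcal D(\mu)\le2\Sigma_B(\mu)-\frac{B-c}{2b}\,\Sigma_B(\mu)\,\alpha^2+o_\iota(1).$$

*Proof.* The two gradients are jointly nondegenerate for $|\alpha|<1$. To see this, use polynomials $\ell^{p-1}\ell'$ with $\ell,\ell'$ linear and $\ell$ vanishing at exactly one of the two points. Put
$$A=\frac1B,\quad \rho=\frac{\Xi'(\alpha)}B,\quad \rho'=\frac{\Xi''(\alpha)}B,\quad B_\pm=\frac{1\pm\rho}{1\pm\alpha},\quad Z=B_+B_-,\quad M=\frac{B_++B_-}2 .$$
In each direction orthogonal to $\omega,\omega'$, the two gradients have variance $B/N$ and correlation $\rho$. For the remaining four coordinates, we bound the Gaussian quadratic form below by that of
$$X_\pm=\frac{(\omega\pm\omega')\cdot(\nabla\mathcal H(\omega)\pm\nabla\mathcal H(\omega'))}{|\omega\pm\omega'|^2}.$$
Both take the value $(\mu_1+\mu_2)/2$. Their covariance matrix is $B/N$ times
$$\begin{pmatrix}B_++\frac{A+\rho'}2&\frac{A-\rho'}2\\[2pt] \frac{A-\rho'}2&B_-+\frac{A+\rho'}2\end{pmatrix},$$
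and the displayed matrix has determinant $D=Z+M(A+\rho')+A\rho'$. So the left side in the lemma is at most $2\Sigma_B(\mu)+S(\alpha)+o_\iota(1)$, where
$$S(\alpha)=-\frac12\log Z+\mu^2A\Big(\frac1{1+A}-\frac{M+\rho'}D\Big).$$
Since $S$ is continuous and $S(0)=0$, it suffices to consider $0<\alpha<1$.

Let $s=\rho/\alpha\in(0,1]$. Then $M=(Z+s)/(1+s)$, and substitution gives
$$S(\alpha)=-\frac12\log Z+\frac{\mu^2A}{1+A}\cdot\frac{Z-1}{A+Z+(A+1)\frac{Z+s\rho'}{s+\rho'}} .\tag{7}$$
The function $\rho$ has nonnegative coefficients summing to one, so it maps the unit disc into itself. Schwarz–Pick gives $\rho'\le Z$. Hence $\frac12\log(B_-/B_+)=\operatorname{artanh}\alpha-\operatorname{artanh}\rho$ increases from $0$ to $\frac12\log A$. As $B_+\le1$, we get $1\le Z\le B_-/B_+\le A$.

The ratio $(Z+s\rho')/(s+\rho')$ is nonincreasing in $\rho'$, so
$$\frac{Z+s\rho'}{s+\rho'}\ge\frac ZM=2\sqrt Z\,\frac{\sqrt{B_-/B_+}}{1+B_-/B_+}\ge\frac{2\sqrt{AZ}}{1+A}.$$
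The last denominator in (7) is therefore at least $4\sqrt{AZ}$. Since $(Z-1)/(\sqrt Z\log Z)$ increases for $Z>1$,
$$S(\alpha)\le-\frac{\log Z}{\log A}\,\Sigma^0_B(\mu)\le-\frac{Z-1}{A-1}\,\Sigma_B(\mu).$$
Finally, $\rho\le\frac cB\alpha+(1-\frac cB)\alpha^2$ gives $Z-1\ge(1-\frac cB)\alpha^2/2$. ∎

## 5. The lower bound

### 5.1 Centres

Assume $\zeta(0)>0$. The function $\zeta(s)-s\zeta'(s)$ decreases strictly from $\zeta(0)$ to $-\varepsilon$ on $[0,1]$. Let $q_*$ be its zero. Define
$$a(q)=\begin{cases}\sqrt{q/\zeta(q)},&q\le q_*,\\ \zeta'(q)^{-1/2},&q\ge q_*,\end{cases}\qquad\lambda(q)=\frac1{a(q)}+a(q)\zeta'(q).$$

Fix $q\in(0,1)$ and put $q_\circ=\min(q,q_*)$. For a large integer $l$, define $x=x^{(l)}$ in three stages.

1. For $j\le l$, set $x_j=a(q_\circ)z_j$. Then $q_j=a(q_\circ)^2\zeta(q_{j-1})$. Since $s/\zeta(s)$ is strictly increasing on $[0,q_*]$, we have $q_l\uparrow q_\circ$ and $x_l\to0$.
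2. If $q>q_*$, append coordinates equal to $x_l$ for as long as $|x|^2\le q$.
3. Append a last coordinate $x_d=0$.

Write $o_l(1)$ for errors that vanish as $l\to\infty$. Thus $|x|^2=q+o_l(1)$.

Put $a_k=x_{k+1}/z_{k+1}$ and $\bar a(s)=a(\max(s,q_\circ))$. Then $a_k=a(q_\circ)$ for $k<l$, $a_{d-1}=0$, and $a_k=\bar a(q_k)+o_l(1)$ uniformly for $k\le d-2$. By convexity of $\zeta$, the $a_k$ decrease for $k\ge l$.

Let $\pi$ be the signed measure with mass $a_k-a_{k+1}$ at $q_k$, for $k\le d-2$. By the preceding facts it has bounded total variation. It converges weakly to $-a'(s)\mathbf 1_{[q_\circ,q]}\,ds$ plus an atom of mass $a(q)$ at $q$.

For $v\in V$, let $r_v$ be the piecewise linear function with $r_v(q_k)=v\cdot m_k$, extended as a constant up to $q$. Then $\int_0^q (r_v')^2\le|v|^2$.

**Lemma 3.** We have $|\nabla\bar H(x)-\lambda(q)x|=o_l(1)$ and
$$\nabla^2\bar H(x)[v,v]=2v\cdot Jv+\int\zeta''r_v^2\,d\pi .$$

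*Proof.* Summation by parts gives $x\cdot\varphi(y)=\sum_k(a_k-a_{k+1})\zeta(y\cdot m_k)$, and the Hessian formula follows. For $j\le d-2$,
$$\frac{\partial_j\bar H(x)}{x_j}=\frac1{a_{j-1}}+a_jc_j+\sum_{k>j}a_k(c_k-c_{k-1}).$$
Up to a uniform $o_l(1)$, this is the value at $s=q_j$ of $1/\bar a(s)+\bar a(s)\zeta'(s)+\int_s^q\bar a\zeta''$. That function has derivative $\bar a'(\zeta'-\bar a^{-2})=0$, so it equals $\lambda(q)$. The last two coordinates of $\nabla\bar H(x)$ are $z_{d-1}$ and $z_d$. They tend to zero, as does $x_{d-1}$. ∎

### 5.2 A criterion for many maxima

For $q\in(0,1)$, $\mu\ge2$ and $\theta\in\mathbb R$, put
$$t=\frac\mu{1+B},\qquad\psi(s)=\frac12\Big(s\zeta''(s)-\frac{qT}c\zeta'(s)\Big),\qquad\kappa=\theta^2q\psi'(q).$$
The quantity $s(s\zeta''/\zeta')'$ is the variance of the degree when the terms of $\zeta'(s)$ are used as weights. Hence $\psi'(q)=\frac c2(s\zeta''/\zeta')'(q)\ge0$, with equality exactly when $\zeta'$ is a monomial. Set
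$$\Omega=\frac1\delta\Big(1+\frac{c^2}B-2tc-\delta T\,(a(q)-t)\Big)+\theta\big(4\psi'(q)-\delta\psi''(q)\big).$$
For $r$ in the Sobolev space $W^{1,2}[q_\circ,q]$ (a single number if $q_\circ=q$), set
$$\mathcal Q(r)=\frac{(1-a\zeta')^2r^2}{s}\Big|_{s=q_\circ}+\int_{q_\circ}^q\Big[\big(r'-a(\zeta'r)'\big)^2+a'\zeta''r^2\Big]ds+\Omega\,r(q)^2 .$$
Call $(q,\mu,\theta)$ *admissible* if

- **(A1)** $\lambda(q)+\theta\delta\psi'(q)=t(B+c)$;
- **(A2)** $\kappa<\frac{B-c}{2b}\Sigma_B(\mu)$;
- **(A3)** $\mathcal Q(r)\ge0$ for all $r$.

These conditions control the gradient, the second moment and the Hessian, respectively.

**Proposition 4.** Let $\mu>2$. Suppose that either $\zeta(0)>0$ and $(q,\mu,\theta)$ is admissible, or $\zeta(0)=q=\theta=\kappa=0$ and $\Sigma_B(\mu)>0$. Then $\Sigma_*:=\Sigma_B(\mu)-\kappa/2$ is positive. For every $\eta_0>0$, w.e.h.p. $H$ has at least $e^{N(\Sigma_*-\eta_0)}$ local maxima with multiplier within $\eta_0$ of $\mu$ and spherical Hessian $\preceq-(\mu-2)/4$.

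*Proof.* Positivity follows from (A2) and $B-c\le b$.

**Step 1: reduction.** Let $\nu=(\mu+2)/2$. Call a unit vector $\sigma$ an *$\eta$-well* if
$$|\nabla H(\sigma)-\mu\sigma|<\eta,\qquad \nabla^2H(\sigma)|_{\sigma^\perp}\prec\nu.$$
We will find $s_0>0$ such that, for every $\eta>0$ and all large $N$,
$$\mathbb P\big(\text{there are at least }e^{N(\Sigma_*-\eta)}\ \eta\text{-wells at mutual distances}>s_0\big)\ge e^{-\eta N}.\tag{8}$$

Assume (8). By Gaussian isoperimetry, with probability at least $1-e^{-\eta N}$ the disorder is within $\ell^2$ distance $3\sqrt{\eta N}$ of this event. Then $H$ has as many separated points at which $|\nabla H-\mu\sigma|=O(\sqrt\eta)$ and the spherical Hessian is $\preceq\nu-\mu+O(\sqrt\eta)$.

If also $\|H\|\le L$, the spherical Hessian is $\preceq-(\mu-2)/4$ on a geodesic ball of fixed radius around each point. For small $\eta$, each ball thus contains a local maximum within $O(\sqrt\eta)$ of its centre. These maxima are distinct, and the proposition follows.

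To prove (8), fix $\eta$. We choose $l$ large, then $\iota$ small, then $N$ large.

**Step 2: the band.** Suppose $\zeta(0)>0$ and use the frame of $x=x^{(l)}$. Condition as in Lemma 1(b), on the event in Lemma 1(a). We evaluate $\delta,c,T,B,t,\psi,\kappa$ with $|x|^2$ in place of $q$. This changes them by $o_l(1)$ and preserves (A2). Below, $\psi'$ and $\psi''$ are evaluated at $|x|^2$.

Since $x_d=0$, (4) and (5) show that
$$\mathcal H(\omega)=\delta^{-1}\tilde H(x+\sqrt\delta\,\omega),\qquad\omega\in V^\perp,$$
is the field of Section 4. Let $H_2(y,\tau)$ be the part of $\tilde H$ of degree two in $\tau$. Its covariance is $\zeta'(y\cdot y')(\tau\cdot\tau')^2/(2N)$. Put
$$Q(\omega)=x\cdot\nabla_yH_2(x,\omega)-\frac{|x|^2T}cH_2(x,\omega).$$
Then $N\operatorname{Cov}(\tilde H(y+\tau),Q(\omega))=\psi(x\cdot y)(\omega\cdot\tau)^2$. As $\psi(|x|^2)=0$, the field $Q$ is independent of $\mathcal H$. Also $N\operatorname{Cov}(\theta Q(\omega),\theta Q(\omega'))=\kappa(\omega\cdot\omega')^2$.

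Fix a unit vector $\omega\perp V$ and $\mu'$ with $|\mu'-\mu|<\iota$. Put $\sigma=x+\sqrt\delta\omega$ and $U=V\oplus\mathbb R\omega$. Let $\mathbb P^*$ be the law obtained by conditioning on $\nabla\mathcal H(\omega)=\mu'\omega$ and tilting by $e^{N\theta Q(\omega)}$. By Gaussian regression, the mean of $\tilde H(\sigma')$ under $\mathbb P^*$ is, up to $O(\iota)$,
$$\frac t{\sqrt\delta}(\omega\cdot\sigma')\big[\zeta(\sigma\cdot\sigma')-\zeta(x\cdot\sigma')\big]+\theta\,\psi(x\cdot\sigma')(\omega\cdot\sigma')^2 .\tag{9}$$
The fluctuations of $\tilde H|_U$ are of order $N^{-1/2}$.

The $V^\perp$ component of $\nabla H(\sigma)$ is $\mu'\sqrt\delta\omega$. By Lemma 3, (9) and (A1), its $V$ component is
$$\big(\lambda(q)+t(1-c)+\theta\delta\psi'\big)x+o_l(1)+o_\iota(1)=\mu x+o_l(1)+o_\iota(1).$$
So the gradient condition for a well holds with $\mathbb P^*$-probability tending to one.

**Step 3: the Hessian.** Decompose $\sigma^\perp=(U\cap\sigma^\perp)\oplus U^\perp$. Splitting by degree in $U^\perp$, the Hessian under $\mathbb P^*$ has the form
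$$\nabla^2H(\sigma)|_{\sigma^\perp}=\begin{pmatrix}\mathcal M+o_\iota(1)&X^{\mathsf T}\\X&W\end{pmatrix}.$$
Here $W$ is a GOE matrix with off-diagonal variance $1/N$. The matrix $X$ is independent of $W$ and has i.i.d. centred rows, with a covariance that we call $\Gamma/N$.

A vector in $U\cap\sigma^\perp$ has the form $\mathbf v=v-r\omega/\sqrt\delta$, with $v\in V$ and $r=v\cdot x$. Lemma 3 and (9) give
$$\mathcal M[\mathbf v]=2v\cdot Jv+\int\zeta''r_v^2\,d\pi+\frac t\delta(2c-\delta T)r^2+\theta(\delta\psi''-4\psi')r^2 .$$
Before the conditioning on $\nabla\mathcal H(\omega)$, a derivative of $\tilde H$ in a direction of $U^\perp$ has, on $U$, covariance $N^{-1}[\zeta(\sigma\cdot\sigma')-\varphi(y)\cdot\varphi(y')]$. On the diagonal at $\sigma$ the bracket equals $B\delta$. Its derivative along $\mathbf v$ in one argument is $-cr$, and in both arguments is $|\mathbf v|^2-|Jv|^2$. Hence
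$$\Gamma[\mathbf v]=|\mathbf v|^2-|Jv|^2-\frac{c^2r^2}{B\delta}.$$

In probability, $\|W\|_{\rm op}\to2$ and $X^{\mathsf T}(\nu-W)^{-1}X\to g\Gamma$, where $\nu=g+g^{-1}$ and $g<1$. The Schur complement of $\nu-W$ in $(\nu-\nabla^2H(\sigma))|_{\sigma^\perp}$ is therefore at least $\nu-2+\mathcal S-o_\iota(1)$, where $\mathcal S=2-\mathcal M-\Gamma$. Explicitly,
$$\mathcal S[\mathbf v]=|v-Jv|^2-\int\zeta''r_v^2\,d\pi+\big(\Omega+Ta(q)+o_l(1)\big)r^2 .$$

We claim that $\liminf_l\min_{|\mathbf v|=1}\mathcal S[\mathbf v]\ge0$. Take any sequence of unit vectors. Along a subsequence, $r_v$ converges uniformly and weakly in $W^{1,2}$ to a function $r$. We have
$$r_{v-Jv}(q_k)=r_v(q_k)-\sum_{j=1}^{k-1}a_j\big(c_jr_v(q_j)-c_{j-1}r_v(q_{j-1})\big).$$
The terms with $j<l$ telescope, and the others form a Riemann–Stieltjes sum. So $r_{v-Jv}$ converges uniformly on $[q_\circ,q]$ to the function $R$ given by
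$$R(q_\circ)=\big((1-a\zeta')r\big)(q_\circ),\qquad R'=r'-a(\zeta'r)'.$$
Since $r_{v-Jv}(0)=0$, Cauchy–Schwarz on $[0,q_\circ]$ and lower semicontinuity on $[q_\circ,q]$ give
$$\liminf|v-Jv|^2\ge R(q_\circ)^2/q_\circ+\int_{q_\circ}^q(R')^2 .$$
Together with the weak convergence of $\pi$, this gives $\liminf\mathcal S[\mathbf v]\ge\mathcal Q(r)\ge0$, proving the claim.

Thus $\sigma$ is an $\eta$-well with $\mathbb P^*$-probability tending to one. If $\zeta(0)=0$, take $V=\{0\}$, $\mathcal H=H$ and $Q=0$. The same conclusion then follows from $\|W\|_{\rm op}\to2$ alone.

**Step 4: moments.** Call a critical point $\omega$ of $\mathcal H$, with multiplier $\mu'$, *good* if:

- $|\mu'-\mu|<\iota$, and $x+\sqrt\delta\omega$ is an $\eta$-well;
- $\theta Q(\omega)<\kappa+\iota$;
- $N^{-1}\log|\det|$ of its spherical Hessian is within $\iota$ of $\mathcal D(\mu')$;
- the derivatives of $\mathcal H$ of order at most three have norm less than $L'$ on the unit ball.

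All four conditions have $\mathbb P^*$-probability tending to one, for a constant $L'$ independent of $\eta,l,\iota$. For the third, the Hessian is $W-\mu'$ and $\mu'>2$. For the fourth, the conditioned field is obtained from the unconditioned one by adding
$$\omega'\mapsto\Xi'(\omega\cdot\omega')\,\omega'\cdot(BI+\omega\omega^{\mathsf T})^{-1}(\mu'\omega-\nabla\mathcal H(\omega)),$$
so regularity applies.

At a good point the spherical Hessian of $\mathcal H$ is $\preceq\nu-\mu+\iota$. The bound $L'$ then implies that distinct good points have overlap at most $1-s_1$, with $s_1>0$ independent of $\eta,l,\iota$. This provides $s_0$.

Let $\mathcal Z=\sum_{\omega\text{ good}}e^{N(\theta Q(\omega)-\kappa)}$. By Kac–Rice and (6),
$$\mathbb E\mathcal Z\ge e^{N(\Sigma_*-o_\iota(1))}.$$
For any positive measure on the sphere, the mean overlap of two samples is nonnegative. So pairs with overlap at least $-\iota$ carry at least a fraction $\iota/(1+\iota)$ of $\mathcal Z^2$. (Negative overlaps are also discarded geometrically in [BS].)

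The diagonal contributes at most $e^{N\iota}\mathcal Z$. For distinct points with overlap $\alpha$, the product of the weights has mean $e^{N(\kappa\alpha^2-\kappa)}$ and is independent of $\mathcal H$. Bound the two determinants using goodness. Kac–Rice for pairs, Lemma 2 and (A2) then give
$$\mathbb E\mathcal Z^2\le(1+\iota^{-1})\big(e^{N\iota}\,\mathbb E\mathcal Z+e^{N(2\Sigma_*+o_\iota(1))}\big)\le e^{No_\iota(1)}(\mathbb E\mathcal Z)^2 .$$
There are at least $e^{-N\iota}\mathcal Z$ good points. The Paley–Zygmund inequality now proves (8). ∎

### 5.3 Proofs of Theorems 1 and 3, and the lower bound in Theorem 2

If $\zeta(0)=0$, Theorem 1 follows from Proposition 4 with $\mu$ slightly above $2$. The function $\Sigma_B$ is continuous and strictly decreasing on $[2,\infty)$, so the proposition also gives the lower bound in Theorem 3. The upper bound follows from Markov's inequality and [BS, Lemma 2.1]. That lemma says that the mean number of local maxima with multiplier in an open set $O$, with $2\notin\partial O$, has exponential rate $\sup_{O\cap[2,\infty)}\Sigma_B$.

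Now assume $\zeta(0)>0$. We find admissible triples with $\mu=2$ and then increase $\mu$ slightly. At $\mu=2$ we have $t=2/(1+B)$ and
$$t(B+c)-2\sqrt c=t(1-\sqrt c)(B-\sqrt c),\tag{10}$$
$$1+\frac{c^2}B-2tc=(1-tc)^2+\frac{c^2b^2}{B(1+B)^2}.\tag{11}$$

**Case 1: $\zeta'$ is not a monomial.** Take $q\ge q_*$ close to one. For Theorem 1, fix $h$ and let $q\to1$. For Theorem 2, take $q=q_*$, which tends to one as $\varepsilon\to0$.

Here $\lambda(q)=2\sqrt c$, and $\psi'(q)$ has a positive limit. Define $\theta$ by (A1). By (1) and (10), $\theta=O(\delta^2)$ and $\kappa=O(\delta^4)$. The right side of (A2) is asymptotic to $b^3/48$, so (A2) holds.

Up to $O(\delta^2)$, we have $1-tc=3b/2$, $a(q)-t=b/2$ and $\delta T=2b$. So (11) gives
$$\Omega=\Big(\frac94+\frac14-1\Big)\frac{b^2}\delta+O(\delta^2)=\frac{3b^2}{2\delta}+O(\delta^2).$$
Put $u=\sqrt{\zeta'}$, so that $a=1/u$ on $[q_*,q]$. The integrand in $\mathcal Q$ is $((1-u)r'-2u'r)^2-2u'^2r^2/u$. Expanding shows that it equals
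$$(1-u)^2\Big(r'-\frac rs\Big)^2+\frac{u(1-u)}s\Big(\frac{s\zeta''}{\zeta'}\Big)'r^2+\Big[\Big(\frac{(1-u)^2}s-2(1-u)u'\Big)r^2\Big]' .$$
The middle term is nonnegative. Also $1-u(q)=b+O(\delta^2)$ and $u'(q)=b/\delta+O(\delta)$. Therefore
$$\mathcal Q(r)\ge 2(1-u)u'r^2\big|_{q_*}+\int_{q_*}^qs^2(1-u)^2\big((r/s)'\big)^2ds-\Big(\frac{b^2}{2\delta}+O(\delta^2)\Big)r(q)^2 .$$
By Cauchy–Schwarz, the first two terms sum to at least $r(q)^2/(q^2\mathcal R)$, where
$$\mathcal R=\frac1{2s^2(1-u)u'}\Big|_{s=q_*}+\int_{q_*}^q\frac{ds}{s^2(1-u)^2}.$$
For fixed $h$ and $q\to1$, we have $\mathcal R\sim\delta/b^2$. For $q=q_*\to1$, we have $\mathcal R\sim\delta/(2b^2)$. In both regimes, eventually
$$\mathcal Q(r)\ge\frac{b^2}{4\delta}r(q)^2 .$$
Now fix $q$, increase $\mu$ slightly, and adjust $\theta$ to keep (A1). In $\mathcal Q$ only $\Omega$ changes, so (A2) and (A3) persist.

**Case 2: $\zeta'(s)=s^k$ with $k\ge1$.** Take $\theta=0$. By Jensen's inequality, $B\ge((1+q)/2)^k>\sqrt c$. So (10) gives $\lambda<t(B+c)$ at $q_*$, while $\lambda(q)\to\infty$ as $q\to0$. Let $q\in(0,q_*)$ be the smallest solution of $\lambda=t(B+c)$. Then (A1) and (A2) hold.

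Write $a=a(q)$. We must check positivity of
$$\delta\mathcal Q(1)=\frac\delta q(1-ac)^2+\Big(1+\frac{c^2}B-2tc\Big)-\delta T(a-t).$$
Since $1-tc=\frac t2\big((1-c)+(B-c)\big)$, (11) shows that the middle term is at least $t^2(1-c)(B-c)>0$. This settles the case $a\le t$.

Suppose $a>t$, so that $a>1$. At the first crossing, $\lambda'\le(t(B+c))'$, where
$$\lambda'=aT-\frac{(1-a^2c)^2}{2aq},\qquad (t(B+c))'=tT+\frac{t^2(1-c)(B-c)}{2\delta}.$$
As $q<q_*$, we have $0\le1-a^2c\le1-ac$. Hence
$$\delta T(a-t)\le\frac\delta{2q}(1-ac)^2+\frac{t^2}2(1-c)(B-c),$$
and $\mathcal Q(1)>0$. As $\mu\downarrow2$, the smallest solution of (A1) tends to $q$. So admissible triples with $\mu>2$ exist.

In both cases, Proposition 4 proves Theorem 1.

For Theorem 2, note that $\varepsilon=\int_{q_*}^1s\zeta''(s)\,ds$, so $b(q_*)\sim\varepsilon/2$. In both cases we used $q\le q_*$, and $\Sigma_{B(q)}(2)$ decreases in $q$. Taking $\mu$ close enough to $2$ gives
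$$\Sigma_*\ge\Sigma_{B(q_*)}(2)-O(\varepsilon^4)=(1+o(1))\frac{\varepsilon^3}{192}.$$
This proves the lower bound. ∎

## 6. The upper bound in Theorem 2

Take $\varepsilon$ small, so that $\zeta(0)\ge h_c^2/2$. In this section the positive constants $C$ and $c_*$ depend only on $\xi$.

Let $x\in\mathbb R^k$ have nonzero coordinates and $q=|x|^2<1$, and use its frame. Let $\phi$ be the angle between $x$ and $z$, and let $z^\perp$ be the component of $z$ orthogonal to $x$. Put
$$P=|z|^2=\zeta(q_{k-1}),\qquad\beta=\frac{\zeta(1)-P}\delta\ge B,\qquad t=\frac\mu{1+\beta},\qquad\gamma=\frac{x\cdot z}P .$$
For $v\in\mathbb R^k$, put $r=v\cdot x$ and $Y=z\cdot Jv$. By (4), $Y=c_{k-1}\,v\cdot m_{k-1}$. Define
$$E(v)=\Sigma_\beta(\mu)+\frac{q\sin^2\phi}{2\delta}+v\cdot z-\beta tr+(\gamma-t)Y+\frac12\Big[B\delta|v|^2+(1-c)r^2-\frac{\delta Y^2}P-\frac{(r-Y)^2}{1+\beta}\Big].$$

**Lemma 5.** Fix $K,R,\delta_{\min}>0$. Suppose $k\le K$, $\delta\ge\delta_{\min}$, $|v|\le R$ and $|\mu|\le L$. For small $\iota$, w.e.h.p. the number of critical points with $|\sigma\cdot e_j-x_j|\le\iota$ for all $j\le k$, and with multiplier within $\iota$ of $\mu$, is at most
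$$\exp N\big(\min\{\Sigma_\beta(\mu),E(v)\}+o_\iota(1)\big).$$
The error is uniform in $x,\mu,v$.

*Proof.* Condition as in Lemma 1(b), on the event in Lemma 1(a). By regularity and Markov's inequality, it suffices to bound the mean number of such points with $\|\nabla^2H(\sigma)\|_{\rm op}<L+1$. We use Kac–Rice. By Lemma 1(c), replacing $y$ by $x$ and the multiplier by $\mu$ changes each exponent below by a uniform $o_\iota(1)$. So write $\sigma=x+\sqrt\delta\omega$ and $U=V\oplus\mathbb R\omega$.

The $U^\perp$ block of the Hessian is a GOE matrix independent of the gradient. Let $\lambda_i$ be its eigenvalues. By interlacing, the determinant is at most a constant independent of $N$ times $\prod_i(|\lambda_i-\mu|+\iota)$. By the semicircle law and Gaussian concentration, this product has mean $e^{N(\mathcal D(\mu)+o_\iota(1))}$.

The $U^\perp$ coordinates of the gradient are independent and centred, with variance $\beta\delta/N$. Their density and the volume of the slice contribute the exponent $\frac12-\frac12\log\beta$.

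The $U$ coordinates are independent of these and nondegenerate. Up to a polynomial factor, their density is at most
$$\exp N\Big(\mathbf v\cdot(\mathbb E\nabla H(\sigma)-\mu\sigma)+\tfrac N2\operatorname{Var}(\mathbf v\cdot\nabla H(\sigma))\Big)$$
for any $\mathbf v\in U$. For $\mathbf v=v+s\omega/\sqrt\delta$, Lemma 1 shows that this exponent is, up to $o_\iota(1)$,
$$v\cdot z+x\cdot Jv-\mu(r+s)+\frac12\Big[B\delta|v|^2+(1-c)r^2-\delta|Jv|^2+(1+\beta)s^2+2s(r-Y)\Big].$$
Choose $s=(\mu-r+Y)/(1+\beta)$. With $v=0$ the total exponent is $\Sigma_\beta(\mu)$. For general $v$, decomposing $Jv$ along and orthogonally to $z$ gives
$$x\cdot Jv-\frac\delta2|Jv|^2\le\gamma Y-\frac{\delta Y^2}{2P}+\frac{q\sin^2\phi}{2\delta}.$$
The total exponent is then at most $E(v)$. ∎

The next lemma is deterministic. *Stage $k$* of a sequence refers to the quantities above for $(x_1,\dots,x_k)$, and $\delta_k=1-q_k$.

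**Lemma 6.** There are $C_0,C$, depending only on $\xi$, such that for small $\varepsilon$ and $\eta=C_0\varepsilon$ one can choose $K,R$ with the following property. Let $x_1,\dots,x_n\ne0$ satisfy $\delta_n>0$ and $\delta_{n-1}\ge\eta$. Suppose that $n=K$ or $\delta_n<\eta$. Then for each $|\mu|\le L$ there are a stage $k\le n$ and $|v|\le R$ with
$$\min\{\Sigma_\beta(\mu),E(v)\}\le C\varepsilon^3.$$

*Proof.* Take $C_0\ge1$ so large that $b\ge2\varepsilon$ whenever $\delta\ge\eta$. We will use
$$\zeta(q)-qB=b-\varepsilon,\qquad b\delta=\zeta(q)-q+\varepsilon.\tag{12}$$

**Case 1: $n=K$ and $\delta_n\ge\eta$.** Choose a stage with $x_k^2\le1/K$, and abbreviate $\zeta=\zeta(q)$. Take $v=-z^\perp/(B\delta)+sx/\sqrt q$, with a bounded $s$ chosen below. Replacing $P,\beta,Y$ by $\zeta,B,cr$ changes $E(v)$ by $O_\varepsilon(K^{-1/2})$, which is at most $\varepsilon^3$ for large $K$.

After this replacement, (2) and (12) bound $E(v)$ by
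$$\frac12\log\frac1B-\frac{\Lambda_1}2\sin^2\phi+s\frac{\zeta+qc}{\sqrt\zeta}\cos\phi-\frac{t^2(1-B^2)}4-st\sqrt q(B+c)+\frac{s^2}2\Big[B\delta-\frac{q\delta c^2}\zeta+\frac{q(1-c)(B+c)}{1+B}\Big],$$
where $\Lambda_1=(b-\varepsilon)/(B\delta)$. The two terms containing $t$ sum to at most $s^2q(B+c)^2/(1-B^2)$. The coefficient of $s^2/2$ then becomes
$$\mathcal W=\frac{\delta(B\zeta-qc^2)}\zeta+\frac{q(B+c)(1+c)}b .$$
Minimising in $s$ gives the bound
$$\frac12\Big(\log\frac1B-\Lambda_1\sin^2\phi-\Lambda_2\cos^2\phi\Big),\qquad\Lambda_2=\frac{(\zeta+qc)^2}{\zeta\mathcal W}.$$
We show that $\Lambda_1,\Lambda_2\ge\log(1/B)$, so that this bound is nonpositive.

If $\delta\le\frac12$, then $\Lambda_1\ge b/B\ge\log(1/B)$. If $\delta>\frac12$, then $\Lambda_1\ge(b-\varepsilon)/B$. This suffices for small $\varepsilon$, because $b/B-\log(1/B)$ is bounded away from zero there.

By (12), $\zeta b\mathcal W=(B\zeta+qc)(\zeta+qc)+\varepsilon(B\zeta-qc^2)$. Thus
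$$\frac b{\Lambda_2}=B+\frac{bqc}{\zeta+qc}+\varepsilon\,\frac{B\zeta-qc^2}{(\zeta+qc)^2}.$$
Here $0\le B\zeta-qc^2\le1-qc^2\le Cb$. In particular $\mathcal W$ is bounded away from zero, so the minimising $s$ is bounded. Also $c\le B$, and (12) gives $\zeta\ge q(1-\varepsilon)$. Hence
$$\frac b{\Lambda_2}\le\frac{2B}{1+B}+C\varepsilon b\le\sqrt B-c_*b^2+C\varepsilon b\le\sqrt B$$
when $C_0$ is large. So $\Lambda_2\ge b/\sqrt B\ge\log(1/B)$. This fixes $C_0$.

**Case 2: $\delta_n<\eta$.** By (3), we may assume $\beta<1$ at every stage. Then
$$\zeta(q_k)-\zeta(q_{k-1})=(\beta-B)\delta_k\le C\delta_k^2 .$$
By convexity of $\zeta$, it follows that $|x_k|\le C\delta_k$ whenever $q_k\ge\frac12$. In particular $\delta_{n-1}\le\eta+C\eta^2$. Let $I=\{k:\eta\le\delta_k\le3\eta\}$. Then
$$\sum_{k\in I}x_k^2\ge\eta,\qquad|x_k|\le C\eta\quad(k\in I).\tag{13}$$

Fix a stage in $I$. There, $q,q_{k-1},P,c,c_{k-1},B,\beta$ are all $1+O(\eta)$. If $|\mu|\ge2$, then $\Sigma_\beta(\mu)\le\Sigma_\beta(2)\le C\eta^3$ and we are done. Otherwise put $\chi=\cos\phi-\mu/2$. By (2),
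$$\Sigma_\beta(\mu)\le C\eta^3+C\eta(1-\mu^2/4)\le C\eta^3+C\eta(\sin^2\phi+|\chi|).$$

The linear part of $E$ is $v\cdot f$, where $f=z-\beta tx+(\gamma-t)c_{k-1}m_{k-1}$. Let $f^\perp$ be its component orthogonal to $x$. Drop the two negative squares from $E$ and minimise over $v$. The minimiser has $|v|\le C/\eta$ and satisfies
$$E(v)\le\Sigma_\beta(\mu)+\frac{q\sin^2\phi}{2\delta}-\frac{|f^\perp|^2}{2B\delta}-\frac{(f\cdot x)^2}{2q(B\delta+(1-c)q)} .$$
The vector $m_{k-1}$ differs from $x$ only in coordinate $k$, so
$$|f^\perp|^2\ge P\sin^2\phi-2|\gamma-t|\,|z_k^\perp x_k|,\qquad\gamma-t=\chi+O(\eta).$$
By (12), $P-qB=b-\varepsilon-O(\eta^2)\ge b/4$.

Next, put $\gamma_0=\sqrt{q/P}$ and $t_0=2/(1+\beta)$, both $1+O(\eta)$, and $\Delta=c_{k-1}q_{k-1}-q=O(\eta)$. Then
$$f\cdot x=\big(q(\gamma_0+\gamma_0^{-1})+\gamma_0\Delta\big)\cos\phi-(2q+t_0\Delta)\frac\mu2=(2+O(\eta))\chi+O(\eta^2).$$
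Combining these estimates gives
$$E(v)\le C\eta^3+C\eta(\sin^2\phi+|\chi|)-c_*\sin^2\phi-c_*\frac{\chi^2}\eta+C\Big(1+\frac{|\chi|}\eta\Big)|z_k^\perp x_k| .$$
Since $|z_k^\perp x_k|\le C\eta\sin\phi$, the terms containing $\chi$ sum to at most $C\eta^3+C\eta\sin^2\phi$. Put $w_k=|z^\perp|^2\le\sin^2\phi$. For small $\eta$, and with new constants,
$$E(v)\le C\big(\eta^3+|z_k^\perp x_k|-c_*w_k\big).\tag{14}$$

It remains to choose the stage. Since $w_k=\min_s\sum_{j\le k}(z_j-sx_j)^2$, we have $w_k-w_{k-1}\ge(z_k^\perp)^2$, with $z^\perp$ taken at stage $k$. Suppose that $|z_k^\perp x_k|>c_*(w_k+C_1\eta^3)$ for every $k\in I$. Then (13) gives
$$\frac1{C_1\eta^3}\ge\sum_{k\in I}\frac{w_k-w_{k-1}}{(w_k+C_1\eta^3)^2}\ge\sum_{k\in I}\frac{c_*^2}{x_k^2}\ge\sum_{k\in I}\frac{c_*^2x_k^2}{C\eta^4}\ge\frac{c_*^2}{C\eta^3}.$$
This is false for a large constant $C_1$. So at some stage, (14) gives $E(v)\le C\eta^3$. ∎

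**Completion of the proof.** Take $\eta,K,R$ from Lemma 6, and let $\iota$ be small. Given a critical point $\sigma$, define $x_k$ recursively as a point of $\iota(\mathbb Z+\frac12)$ nearest to $\sigma\cdot e_k$. This is possible because $e_k$ is determined by $H$ and $x_1,\dots,x_{k-1}$. Stop at the first $n$ with $n=K$ or $\delta_n<\eta$. The set of possible sequences is finite and independent of $N$, so w.e.h.p. Lemma 1(a) holds for all of them.

We check that $\delta_n$ is bounded below. Apply Lemma 1(a) to $(x_1,\dots,x_n,0)$, and use $\nabla H(\sigma)=\mu\sigma$ with $|\mu|\le L$. This gives
$$z_{n+1}-\iota\le e_{n+1}\cdot\nabla H(m_n)\le2L|\sigma-m_n| .$$
Since $|\sigma-m_n|^2=\delta_n+o_\iota(1)$ and $\delta_{n-1}\ge\eta$,
$$\zeta(1-\delta_n)-\zeta(1-\eta)\le4L^2\delta_n+o_\iota(1).$$
For small $\iota$ this forces $\delta_n\ge\delta_{\min}$, for some $\delta_{\min}>0$ independent of $\iota$.

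Round the multiplier of $\sigma$ to a finite $\iota$-net of $[-L,L]$. By Lemma 6, $\sigma$ belongs to one of finitely many classes to which Lemma 5 applies with exponent at most $C\varepsilon^3+o_\iota(1)$. Taking $\iota$ small and summing over the classes gives $\mathcal N\le e^{(C+1)\varepsilon^3N}$ w.e.h.p. This proves Theorem 2. ∎
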